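# Almost affine codes fill the entropy cone

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the natural matroid of every integer point in the interior of the almost entropic cone is represented exactly by an almost affine code. Hence entropic matroids satisfy no linear rank inequalities beyond the information inequalities. In particular, there is an entropic matroid that is not multilinear, which answers a 1998 question of Simonis and Ashikhmin. There is also an ideal access structure whose dual has information ratio greater than one, which settles the duality problem for perfect secret sharing. An infinite-dimensional version of the construction disproves the conjecture of Pendavingh and van Zwam that matroids representable over skew partial fields satisfy Ingleton's inequality.

## 1. Introduction

Let $M$ be a matroid on $E$ with rank function $r$, and let $\Sigma$ be a set with at least two elements. A set $C\subseteq\Sigma^E$ *represents* $M$ if, for every $X\subseteq E$ and every basis $I$ of $X$, the projection $C|_X\to\Sigma^I$ is a bijection.

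For finite $\Sigma$ this says that $C|_X$ has exactly $|\Sigma|^{r(X)}$ elements, so $C$ is an *almost affine code* [SA]. The coordinates of a uniformly random codeword then have joint entropies $r(X)\log|\Sigma|$, and $M$ is called *entropic*, or partition representable. These are the matroids of ideal perfect secret sharing schemes [BD].

The standard examples are the *multilinear* matroids, for which a positive multiple of $r$ is the rank function of a subspace arrangement over a field. They are closed under duality. They also satisfy Ingleton's inequality [In]: for any four sets $A_1,\dots,A_4$, the function $f(S)=r(\bigcup_{i\in S}A_i)$ obeys
$$f(12)+f(13)+f(14)+f(23)+f(24)\ \ge\ f(1)+f(2)+f(34)+f(123)+f(124).\tag{1}$$

### Three problems and previous results

**Is every entropic matroid multilinear?** Simonis and Ashikhmin [SA] asked this in 1998. The answer is yes for alphabets of size 2 and 3 [BD, SA, M99], size 4 [BBFM, KK1] and size 5 [KK2].

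**Is the dual of an entropic matroid entropic?** Equivalently, is the dual of an ideal access structure ideal? More generally, do an access structure and its dual have the same optimal information ratio? These are Conjectures 2 and 1 in [Cs]. Building on Kaced [Ka] and Matúš [M07], Csirmaz [Cs] gave a counterexample in a relaxed model that allows errors in recovery and privacy, and left the perfect model open. The analogous question for algebraic matroids was recently answered negatively [LL].

**Do matroids representable over skew partial fields satisfy (1)?** Pendavingh and van Zwam [PvZ] introduced these representations as a common generalization of skew-linear and multilinear ones, and conjectured that they do (Conjecture 6.2). Their stronger Conjecture 6.1 would make all such matroids multilinear. It fails because of a skew-linear example in [KPY], but skew-linear matroids satisfy (1).

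We answer all three questions negatively, as consequences of two general existence theorems.

### Results

Let $N=\{1,\dots,n\}$. The *almost entropic cone* $\overline\Gamma_n\subseteq\mathbb R^{2^n-1}$ is the closure of the set of entropy vectors $(H(X_S))_{\emptyset\ne S\subseteq N}$ of finitely valued random variables. It is a convex cone [ZY]. It has nonempty interior, since it contains the basis of $\mathbb R^{2^n-1}$ formed by the vectors
$$u_U(S)=\mathbf 1[U\cap S\neq\emptyset],\qquad \emptyset\neq U\subseteq N.$$
All set functions vanish at $\emptyset$.

For an integer polymatroid $f$ on $N$, take disjoint sets $E_i$ of size $f(\{i\})$, and put $E_S=\bigcup_{i\in S}E_i$ and $E=E_N$. In the *natural matroid* $M_f$, a set $I\subseteq E$ is independent if $|I\cap E_S|\le f(S)$ for all $S$. This matroid satisfies $r(E_S)=f(S)$ [He].

Matúš [M07, Theorem 4] proved that if $f\in\overline\Gamma_n$, then the rank function of $M_f$ is a limit of entropy vectors (see also [KT]). Our main theorem gives an exact representation.

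**Theorem 1.** *Let $f$ be an integer point in the interior of $\overline\Gamma_n$, and let $q\ge2$ be an integer. For every sufficiently large $L$, the matroid $M_f$ is represented by an almost affine code over an alphabet of size $q^L$.*

Membership in the cone is clearly necessary. The word "interior" cannot be dropped: the direct sum of the Fano and non-Fano matroids is almost entropic but not entropic [M99].

**Corollary 2.** *A homogeneous linear inequality holds for the ranks of unions of $n$ subsets in every entropic matroid if and only if it holds for the joint entropies of every $n$ finitely valued random variables.*

**Corollary 3.** *There is an entropic matroid of rank 48 on 88 elements that violates (1), and so is not multilinear.*

**Corollary 4.** *There is an entropic matroid whose dual is not even almost entropic.*

The *information ratio* of an access structure is the infimum, over perfect schemes realizing it, of the largest share entropy divided by the secret entropy.

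**Corollary 5.** *There is an ideal access structure whose dual has information ratio greater than 1. There is also an ideal access structure whose information ratio is greater than 1 when only multilinear schemes are allowed.*

Call a polymatroid *strict* if it is strictly increasing and $f(S)+f(T)>f(S\cup T)+f(S\cap T)$ for all incomparable $S,T$. Interior points of $\overline\Gamma_n$ are strict.

**Theorem 6.** *Let $R$ be the ring of row-finite countably infinite matrices over any field. For every strict integer polymatroid $f$, the matroid $M_f$ is representable over the skew partial field $(R,R^*)$.*

Strict rational polymatroids are dense among all polymatroids. So every homogeneous linear rank inequality valid over all skew partial fields follows from the polymatroid axioms. In particular, the matroid of Corollary 3 refutes Conjecture 6.2 of [PvZ].

### Outline

Section 2 reduces the construction of a code to an exact equidistribution problem. In infinite dimension that problem is trivial, which gives Theorem 6. Section 3 shows that after erasing a few coordinates of independent copies of a random vector, small errors in its marginals can be corrected exactly. Section 4 uses this to build sources with exact uniformity and independence properties. Section 5 proves Theorem 1, and Section 6 proves the corollaries.

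Several ingredients adapt familiar ideas: replicated secret sharing [ISN], the double complex proof of the nerve theorem, signed corrections of designs [GJ], type classes [CY], random hashing [M07], and the staggering of blocks in universal coding [HU].

## 2. From equidistribution to a code

Fix a strict integer polymatroid $f$.

### Steps and slots

A *step* is a triple $w=(T,S,J)$ with $T\subsetneq S\subseteq N$ and $J\subseteq E_{S\setminus T}$ such that
$$|J|=f(S)-f(T),\qquad |J\cap E_U|<f(U)-f(T)\quad\text{for }T\subsetneq U\subsetneq S.\tag{2}$$
We write $T_w,S_w,J_w$ for its entries and put $\widehat w=E_T\cup J$. Let $\mathcal W$ be the set of steps.

**Lemma 7.** *Let $w=(T,S,J)$ and $w'=(T',S',J')$ be distinct steps with $T\subseteq T'$ and $S\not\subseteq T'$. Then $J\not\subseteq\widehat{w'}$.*

*Proof.* Suppose $J\subseteq\widehat{w'}$. For $i\in S\setminus T$, (2) gives $|J\cap E_i|\ge f(S)-f(S-i)>0$. Hence $S\subseteq S'$. Put $U=S\cap T'$, so that $T\subseteq U\subsetneq S$. By (2) and submodularity,
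$$f(S)-f(U)\le|J\setminus E_U|\le|J'\cap E_{S\cup T'}|\le f(S\cup T')-f(T')\le f(S)-f(U).$$
All four inequalities are therefore equalities. The first forces $U=T$, the third forces $S\cup T'=S'$, and the fourth forces $T'\subseteq S$ by strictness. Thus $T'=T$, $S'=S$ and $J'=J$, a contradiction. ∎

A *slot* is a pair $(w,w')$ of distinct steps with $S_{w'}\subseteq S_w$ and $S_{w'}\not\subseteq T_w$. Its *owner* is $w$ and its *target* is $w'$. Let $\Pi$ be the set of slots, and define
$$\Pi(S)=\{\text{slots whose owner }w\text{ has }S\not\subseteq T_w\},\qquad \mathcal W(S)=\{w:S_w\subseteq S\}.$$
Both families increase with $S$ and are empty for $S=\emptyset$. Every slot with target in $\mathcal W(S)$ lies in $\Pi(S)$.

Let $w=(T,S,J)$ be a step. The slots owned by $w$ lie in $\Pi(S)\setminus\Pi(T)$. Their targets are the steps of $\mathcal W(S)\setminus\mathcal W(T)$ other than $w$, each occurring once. Let $\Pi_w$ consist of the remaining slots of $\Pi(S)\setminus\Pi(T)$. With $\chi(S)=|\Pi(S)|-|\mathcal W(S)|$, we get
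$$\chi(S)-\chi(T)=|\Pi_w|-1.\tag{3}$$
For each $\pi\in\Pi_w$, with owner $w'$ say, Lemma 7 lets us fix a *pivot* $e_w(\pi)\in J\setminus\widehat{w'}$.

### The construction

Let $D,D'$ be abelian groups and put $\Sigma=D^\Pi\oplus D'$. Vectors indexed by a subset of $\Pi$ are extended by zero.

For $e\in E$, define $\iota_e:D^\Pi\to\Sigma$ by keeping the coordinates whose owner $w$ has $e\notin\widehat w$, and setting all other coordinates to zero. If $e\in E_i$, then $\iota_e$ depends only on the coordinates in $\Pi(\{i\})$. Write $\iota_J=(\iota_e)_{e\in J}$, and similarly for other families of maps.

For a step $w=(T,S,J)$, define
$$\Xi_w=\iota_J(D^{\Pi_w})\subseteq\Sigma^J,\qquad \Lambda_w:\Sigma^J\to D^{\Pi_w},\quad(\Lambda_wy)_\pi=(y_{e_w(\pi)})_\pi.$$
By the choice of pivots, $\Lambda_w\iota_J$ is the identity on $D^{\Pi_w}$. Hence
$$\Sigma^J=\Xi_w\oplus\ker\Lambda_w,\qquad \Xi_w\cong D^{\Pi_w}.\tag{4}$$

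A *system* is a family of sets $\Omega_S$, $S\subseteq N$, with compatible restriction maps $\Omega_S\to\Omega_T$ for $T\subseteq S$, such that $\Omega_\emptyset$ is a single point. A function on $\Omega_T$ is also regarded as a function on $\Omega_S$.

**Proposition 8.** *Suppose we are given a system, maps $H_e:\Omega_{\{i\}}\to\Sigma$ for $e\in E_i$, and for each step $w=(T,S,J)$ a map $\kappa_w:\Omega_S\to D$ such that*
$$\Omega_S\to\Omega_T\times(\Sigma^J/\Xi_w)\times D,\qquad\omega\mapsto\big(\omega|_T,\ H_J(\omega)+\Xi_w,\ \kappa_w(\omega)\big)\tag{5}$$
*is a bijection. Then some $C\subseteq\Sigma^E$ represents $M_f$. If all the data are linear over a field, then $C$ is a linear subspace.*

*Proof.* For $\rho\in D^\Pi$, let $\operatorname{sum}_w(\rho)$ be the sum of its coordinates with target $w$. Let $C_S$ be the set of pairs $(\omega,\rho)\in\Omega_S\times D^{\Pi(S)}$ that satisfy, for every $w\in\mathcal W(S)$,
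$$\kappa_w(\omega)=\operatorname{sum}_w\big(\rho+\Lambda_wH_{J_w}(\omega)\big).\tag{6}$$
Restriction maps $C_S$ into $C_T$ for $T\subseteq S$. For $e\in E_S$ define
$$y_e=H_e(\omega)+\iota_e(\rho).$$
These functions are compatible with restriction.

*Claim. For every step $w=(T,S,J)$, restriction together with $y_J$ gives a bijection $C_S\to C_T\times\Sigma^J$.*

Fix $(\omega^0,\rho^0)\in C_T$ and $y\in\Sigma^J$. A preimage must have the form $(\omega,\rho^0+\rho^1+\rho^2)$, where $\omega|_T=\omega^0$, the vector $\rho^1$ is supported on $\Pi_w$, and $\rho^2$ is supported on the slots owned by $w$.

Put $y'=y-\iota_J(\rho^0)$. Since $J\subseteq\widehat w$, we have $\iota_J(\rho^2)=0$. By (4), the condition $y_J=y$ is therefore equivalent to
$$H_J(\omega)+\Xi_w=y'+\Xi_w,\qquad\rho^1=\Lambda_w\big(y'-H_J(\omega)\big).$$
No slot owned by $w$ has target $w$, so equation (6) for $w$ becomes
$$\kappa_w(\omega)=\operatorname{sum}_w(\rho^0+\Lambda_wy').$$
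By (5), these conditions have exactly one solution $(\omega,\rho^1)$.

The equations for $\mathcal W(T)$ already hold. Each remaining equation belongs to a step $w'\in\mathcal W(S)\setminus\mathcal W(T)$ with $w'\ne w$. It involves exactly one coordinate of $\rho^2$, namely the slot $(w,w')$, with coefficient 1. So there is exactly one solution $\rho^2$. This proves the claim.

We next show, by induction on $|S|$, that $y_I:C_S\to\Sigma^I$ is bijective for every basis $I$ of $E_S$. This is trivial for $S=\emptyset$. Otherwise choose a maximal $T\subsetneq S$ with $|I\cap E_T|=f(T)$. Then $I\cap E_T$ is a basis of $E_T$, and $(T,S,I\setminus E_T)$ is a step. The claim completes the induction.

Let $C=y_E(C_N)$, and let $I$ be a basis of $X\subseteq E$. The projection $C|_X\to\Sigma^I$ is onto, because $I$ extends to a basis of $E$. For $e\in X\setminus I$, the set $I+e$ is dependent, so some $S$ has $e\in E_S$ and $|I\cap E_S|=f(S)$. Then $y_I$ determines the restriction to $C_S$, and hence $y_e$. So the projection is injective. ∎

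### Proof of Theorem 6

We recall the definition from [PvZ]. A representation of $M$ over $(R,R^*)$ is a left submodule of $R^E$, whose members are called chains, with two properties. The minimal supports of nonzero chains are the cocircuits of $M$. Every chain with such a support is a left multiple of a chain with entries in $R^*\cup\{0\}$.

Take $D=D'$ to be a vector space of countably infinite dimension. Put $\Omega_S=\Sigma^{E_S}\oplus D^S$, and let the restrictions and the maps $H_e$ be coordinate projections. For each step, the map $\Omega_S\to\Omega_T\times\Sigma^J/\Xi_w$ is onto, and its kernel has countably infinite dimension. So some linear $\kappa_w$ makes (5) bijective. Proposition 8 gives a subspace $C\subseteq\Sigma^E$ representing $M_f$.

Write linear maps on the right, identify $R$ with $\operatorname{End}(\Sigma)$, and let $p_e:C\to\Sigma$ be the coordinate maps. The chains $(\psi p_e)_{e\in E}$, for linear $\psi:\Sigma\to C$, form a left $R$-module.

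For a hyperplane $F$ of $M_f$, let $C^F$ be the space of codewords vanishing on $F$. A codeword vanishes on $F$ as soon as it vanishes on a basis of $F$. Hence $p_e:C^F\to\Sigma$ is an isomorphism for each $e\notin F$. An isomorphism $\Sigma\to C^F$ therefore gives a chain with zeros on $F$ and units elsewhere. Every chain vanishing on $F$ is a left multiple of this one.

Finally, the zero set of a nonzero chain contains no basis, so it lies in a hyperplane. Both required properties follow. ∎

## 3. Correcting marginals after erasure

From now on fix $q\ge2$. All random variables take finitely many values, and a *value* means one of positive probability.

Let $X=(X_v)_{v\in V}$ be a random vector, let $t=|V|$, and let $K\ge t$. Fix a set $\mathcal P$ of *patterns* whose size is a power of $q$. Each pattern *erases* a $t$-subset of $\{1,\dots,K\}$, and every $t$-subset is erased by some pattern.

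Under the law $P_0$, let $a=(a^1,\dots,a^K)$ be independent copies of $X$, and let $\alpha=(\alpha_v)_{v\in V}$ be independent uniform patterns, independent of $a$. Define
$$Z_v=\big(\alpha_v,\ (a_v^k)_{k\text{ not erased by }\alpha_v}\big).$$

Let $\emptyset\ne A\subseteq V$. An *$A$-correction* is a real function $\varphi(a_A,\alpha_A)$ whose average over $\alpha_v$ is zero for every $v\in A$, the other arguments being fixed. The signed measure $\varphi P_0$ has two immediate properties.

* **(C1)** If $A\not\subseteq B$, its $Z_B$-marginal is zero. In particular, its total mass is zero.
* **(C2)** If $A\subseteq B$, $v\notin B$, and $X_v$ is independent of $X_B$, then its $(Z_B,Z_v)$-marginal is the product of its $Z_B$-marginal and the $P_0$-law of $Z_v$.

An *$A$-cycle* is a function $g$ from the $P_0$-support of $Z_A$ to an abelian group, whose sum over $z_v$ is zero for every $v\in A$, the other coordinates being fixed.

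**Lemma 9.** *There is a constant $c=c(t,K,|\mathcal P|)$, independent of the law of $X$, with the following properties.*

*(a) Let $g$ be a real $A$-cycle with $|g(z)|\le\eta P_0(Z_A=z)$ for all $z$. Then $g$ is the $Z_A$-marginal of $\varphi P_0$ for an $A$-correction with $|\varphi|\le c\eta$.*

*(b) Let $g$ be an $A$-cycle with values in $\mathbb R/\delta\mathbb Z$, and let $p_{\min}$ be the least probability of a value of $X_A$. Then $g$ is the reduction modulo $\delta$ of the $Z_A$-marginal of $\varphi P_0$ for an $A$-correction with $|\varphi|\le c\,\delta\,p_{\min}^{-K}$.*

*Proof.* Let $\mathcal X$ be the support of $X_A$, and let $\mu$ be the product law on $\mathcal X^K$. For $B\subseteq A$ and a value $z$ of $Z_B$, let $F(z)\subseteq\mathcal X^K$ be the set of points that yield $z$ under the patterns recorded in $z$. This is a nonempty product set $F_1\times\dots\times F_K$. For $B=\emptyset$ it is all of $\mathcal X^K$.

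**A double complex.** To each $F_k$ attach the chain complex that is free on $F_k^{j+1}$ in degree $j\ge0$, with the usual alternating boundary. To $F(z)$ attach the tensor product of these complexes, augmented by one generator in degree $-1$.

Its basis elements $\sigma=\sigma_1\otimes\dots\otimes\sigma_K$ of degree $j\geq0$ are called *cells*. A *vertex* of $\sigma$ is a point whose $k$th coordinate is an entry of $\sigma_k$ for every $k$. The vertices of a cell of degree $j$ agree outside a set of at most $j$ positions.

For $0\le p\le|A|$ and $j\ge-1$, consider the pairs $(z,\sigma)$ in which $z$ is a value of some $Z_B$ with $B\subseteq A$ and $|B|=p$, and $\sigma$ is a basis element of degree $j$ for $F(z)$. Let $G_{p,j}$ be the group of formal combinations of these pairs. Coefficients lie in $\mathbb R$ for (a), and in $\mathbb R/\delta\mathbb Z$ for (b).

There are two commuting differentials. The map $\partial:G_{p,j}\to G_{p,j-1}$ takes the boundary of $\sigma$. The map $d:G_{p,j}\to G_{p-1,j}$ is the alternating sum, for a fixed order on $A$, of the deletions of one component of $z$.

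**Inverting $\partial$.** For $o\in F(z)$, let $s_o$ send the generator of degree $-1$ to $o$, and put
$$s_o\sigma=\sum_k(o_1)\otimes\dots\otimes(o_{k-1})\otimes(o_k,\sigma_k)\otimes\sigma_{k+1}\otimes\dots\otimes\sigma_K.$$
The sum is over those $k$ for which $\sigma_1,\dots,\sigma_{k-1}$ have degree zero. This is the standard contraction of a tensor product of cones, so $\partial s_o+s_o\partial=1$.

In case (b), define $s:G_{p,j}\to G_{p,j+1}$ by choosing any $o$ for each $z$. In case (a), define $s$ by averaging $s_o$ over $o\sim\mu(\,\cdot\mid F(z))$. In both cases $\partial s+s\partial=1$.

**Inverting $d$.** Fix a cell $\sigma$ of $\mathcal X^K$ of degree at most $t$. Let $\mathcal P_v(\sigma)$ be the set of patterns under which all vertices of $\sigma$ give the same value of $Z_v$. This set is nonempty, because some pattern erases every position at which the vertices differ.

A pair $(z,\sigma)$ amounts to a set $B\subseteq A$ together with a pattern in $\mathcal P_v(\sigma)$ for each $v\in B$. So, over $\mathbb Z$, the $d$-complex of these pairs is
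$$\bigotimes_{v\in A}\big(\mathbb Z^{\mathcal P_v(\sigma)}\xrightarrow{\ \text{sum}\ }\mathbb Z\big).$$
Each factor is the direct sum of a contractible complex and a free group in degree 1. The product is therefore the direct sum of a contractible complex and a free group in degree $|A|$.

Thus, for $p<|A|$ and $0\le j\le t$, there is a map $\tau:G_{p,j}\to G_{p+1,j}$ with $d\tau\xi=\xi$ whenever $d\xi=0$. It does not change cells. On each cell it is given by an integer matrix depending only on the sets $\mathcal P_v(\sigma)$, so its entries are bounded in terms of $t$ and $|\mathcal P|$.

**The diagram chase.** We prove the following by induction on $p$:

> If $p+j=|A|$, $j\ge0$, and $x\in G_{p,j-1}$ has $dx=0$ and $\partial x=0$, then $x=\partial\xi$ for some $\xi\in G_{p,j}$ with $d\xi=0$.

For $p=0$, take $\xi=sx$. For $p>0$, the element $dsx\in G_{p-1,j}$ is killed by both differentials. By induction $dsx=\partial\xi'$ with $d\xi'=0$. Put
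$$\xi=sx-\partial\tau\xi'.$$
This is defined since $j+1\le|A|\le t$. We have $\partial\xi=x$ and $d\xi=dsx-\partial\xi'=0$, as required.

Apply this to $g\in G_{|A|,-1}$. The resulting $\xi\in G_{|A|,0}$ is a function of $(a_A,\alpha_A)$. The equation $\partial\xi=g$ says that its $Z_A$-marginal is $g$. The equation $d\xi=0$ says that its sum over each $\alpha_v$ is zero.

**The bound in (a).** For $j\ge0$, give $G_{p,j}$ the norm
$$\|x\|=\max_{z,\ a\in F(z)}\ \frac1{\mu(a)}\sum_{\sigma\text{ having vertex }a}|x(z,\sigma)|.$$
Since $|g(z)|\le\eta\,\mu(F(z))$, we have $\|sg\|\le\eta$.

A given point lies in $F(z)$ for at most $(1+|\mathcal P|)^t$ choices of $z$. In the nonnegative degrees used above, each of $d,\partial,\tau$ sends a basis element to a bounded combination of basis elements with no new vertices. So these maps have norms bounded in terms of $t,K,|\mathcal P|$.

The chain $s_o\sigma$ has at most $K$ terms. Each of their vertices has the form $(o_1,\dots,o_k,a_{k+1},\dots,a_K)$, where $0\le k\le K$ and $a$ is a vertex of $\sigma$. The measure $\mu(\,\cdot\mid F(z))$ is a product measure, so it is preserved when the first $k$ coordinates are resampled. It follows that $\|sx\|\le K(K+1)\|x\|$.

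The chase applies these maps a bounded number of times, so $\|\xi\|\le c'\eta$ with $c'=c'(t,K,|\mathcal P|)$. Take $\varphi=|\mathcal P|^{|A|}\xi/\mu$.

**The bound in (b).** Fix a pattern $*$. For each $a_A$, the function $\xi(a_A,\cdot)$ has all line sums zero. It is therefore a combination of the functions
$$\bigotimes_{v\in A}(\mathbf 1_{\beta_v}-\mathbf 1_*),\qquad\beta\in(\mathcal P\setminus\{*\})^A,$$
with coefficients $\xi(a_A,\beta)$. Lift these coefficients to $[0,\delta)$. This gives a real lift $\tilde\xi$ with zero line sums and $|\tilde\xi|\le|\mathcal P|^t\delta$. Take $\varphi=|\mathcal P|^{|A|}\tilde\xi/\mu$. ∎

## 4. Exact sources

Write $\mathbb Z_q=\mathbb Z/q\mathbb Z$.

**Proposition 10.** *Let $h\in\overline\Gamma_n$ and $\varepsilon>0$. There are $\lambda>0$ and random variables $\omega_S$, $S\subseteq N$, such that $\omega_\emptyset$ is constant, $\omega_T$ is a function of $\omega_S$ for $T\subseteq S$, and the following hold.*

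1. *Each $\omega_S$ is uniform on a set of size $q^{m(S)}$, where $m(S)$ is an integer and $|m(S)/\lambda-h(S)|\le\varepsilon$.*
2. *For all $T\subseteq N$ and $i\notin T$, there is a function $X_{(T,i)}$ of $\omega_{\{i\}}$ that is independent of $\omega_T$ and uniform on $\mathbb Z_q^\ell$, for some $\ell\ge\lambda(h(T+i)-h(T)-\varepsilon)$.*

The rates here are approximate, but the uniformity and the independence are exact.

*Proof.* By density, we may assume that $h$ is the entropy vector, in base $q$, of a distribution with rational probabilities. Put
$$V=N\cup\{(T,i):T\subseteq N,\ i\in N\setminus T\},\qquad t=|V|.$$
Let $V_S$ consist of $S$ and all pairs $(T,i)$ with $i\in S$. For $v=(T,i)$, put $\Delta_v=h(T+i)-h(T)$.

Extend $h$ to subsets of $V$ by adding the pairs $v=(T,i)$ one at a time. For each set $A$ of elements already present, set
$$h(A+v)=\min\{h(A)+\Delta_v,\ h(A\cup\{i\})\}.\tag{7}$$
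Then $0\le h\le h(N)$ and $h(V_S)=h(S)$.

An *$\varepsilon$-model at scale $\lambda$* is a random vector $(X_v)_{v\in V}$ satisfying three conditions.

* **(M1)** For every $A\subseteq V$, each value of $X_A$ has probability between $q^{-\lambda(h(A)+\varepsilon)}$ and $q^{-\lambda(h(A)-\varepsilon)}$.
* **(M2)** For $v=(T,i)$, the variable $X_v$ lies in a set $Y_v$ whose size is a power of $q$ and is at least $q^{\lambda(\Delta_v-\varepsilon)}$.
* **(M3)** For $v=(T,i)$, the variable $X_v$ is uniform on $Y_v$ and independent of $X_{V_T}$.

Say that $v=(T,i)$ is *free in* $A$ if $v\in A\subseteq V_T+v$. It is then free in every subset of $A$ containing it.

We use Section 3 with a fixed $K\ge\max\{t,\ t^2h(N)/\varepsilon\}$. The following observation will be needed twice.

> **(E)** Suppose $X$ satisfies (M1) and (M2), and $\lambda$ is large in terms of $\varepsilon,t,|\mathcal P|$. Under any law $P$ with $\frac12P_0\le P\le2P_0$, the vector $Z$ satisfies (M1) and (M2) with error $3\varepsilon$, scale $K\lambda$, and alphabets $\mathcal P\times Y_v^{K-t}$.

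Indeed, $P_0(Z_A=z)$ is $|\mathcal P|^{-|A|}$ times a product of $K$ probabilities of values of subvectors of $X_A$. All but at most $t^2$ of these subvectors are $X_A$ itself. The exceptional factors lie between $q^{-\lambda(h(A)+\varepsilon)}$ and 1. Since $t^2h(N)\le\varepsilon K$, both (M1) and (M2) follow.

### Stage 1: models exist for every $\varepsilon$

Let $\lambda\to\infty$ through multiples of the common denominator of the given distribution. Let $X_1,\dots,X_n$ be the rows of a uniformly random $n\times\lambda$ array whose columns have exactly that empirical distribution. For $S\subseteq N$, the vector $X_S$ is uniform on a set of size $q^{\lambda h(S)+O(\log\lambda)}$.

Add the variables $X_v$, $v=(T,i)$, in the order used in (7). Take $|Y_v|=q^{\ell_v}$ with
$$\ell_v=\max\{0,\lfloor\lambda\Delta_v-\lambda^{2/3}\rfloor\},$$
and let $X_v$ be the image of $X_i$ under a map to $Y_v$ chosen as follows.

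Consider a set $A$ of earlier elements, a value $x$ of $X_A$, and $y\in Y_v$. Count the values of $X_i$ that are compatible with $x$ and are mapped to $y$. For a uniformly random map, this count is binomial, with mean $m$ say. By Bernstein's inequality, it is within $\lambda^2+\lambda\sqrt m$ of $m$, except with probability at most $2e^{-\lambda^2/2}$. There are only $q^{O(\lambda)}$ triples $(A,x,y)$, so we can fix a map satisfying all these estimates.

Each nonzero count is then $\max\{1,m\}\,q^{o(\lambda)}$. Assume inductively that values of $X_B$ have probability $q^{-\lambda h(B)+o(\lambda)}$ for all sets $B$ of earlier elements. Then
$$m=q^{\lambda(h(A\cup\{i\})-h(A)-\Delta_v)+o(\lambda)},$$
and (7) gives the same estimate for $B=A+v$. So (M1) and (M2) hold for large $\lambda$.

When $A=T$, either $\ell_v=0$ or $m\ge\lambda^3$. Also, $X_i$ is conditionally uniform given $X_T$, and $X_T$ determines $X_{V_T}$. Therefore
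$$\Pr(X_v=y\mid X_{V_T}=x)=\frac{1+o(1)}{|Y_v|}\tag{8}$$
uniformly over all values $x$ and all $y\in Y_v$.

Now form $Z$. Write $P_A$ for the law of $Z_A$ under $P$, and $\mathsf U_v$ for the uniform law on $\mathcal P\times Y_v^{K-t}$. Start with $P=P_0$, and process the sets having a free element in order of nondecreasing size. We maintain that $P=(1+o(1))P_0$ pointwise, and that
$$P_A=P_{A-v}\otimes\mathsf U_v\quad\text{for every processed }A\text{ and every }v\text{ free in }A.\tag{9}$$

Let $A$ be the next set, let $v$ be free in it, and put $g=P_{A-v}\otimes\mathsf U_v-P_A$. By (8), $|g|\le o(1)P_0(Z_A=\cdot)$. The sum of $g$ over $z_v$ is zero. Its sum over any other $z_{v'}$ is zero by (9) for $A-v'$. So $g$ is an $A$-cycle.

Add to $P$ the measure $\varphi P_0$ given by Lemma 9(a). The constant in that lemma does not depend on $\lambda$, so $\varphi=o(1)$. By (C1), the marginals of previously processed sets and of proper subsets of $A$ are unchanged. Thus (9) now holds for $A$ and $v$. If $v'$ is also free in $A$, then (9) for $A-v$ gives
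$$P_A=P_{A-v-v'}\otimes\mathsf U_{v'}\otimes\mathsf U_v,$$
so (9) holds for $v'$ too.

At the end, (9) for the sets $V_T+v$ is exactly (M3). By (E), we have a $3\varepsilon$-model.

### Stage 2: making all probabilities powers of $q$

Call a model *$q$-adic at $A$* if the probability of every value of $X_A$ is an integer power of $q$. List the subsets of $V$ in order of nondecreasing size. We show by induction that, for every initial segment of the list and every $\varepsilon$, some $\varepsilon$-model is $q$-adic on that segment. Stage 1 handles the segment $\{\emptyset\}$.

Let $A$ be the next set, and let $X$ be an $\varepsilon$-model that is $q$-adic at all earlier sets. Taking independent copies preserves these properties, so we may assume that its scale $\lambda$ is as large as we wish. If $A$ has a free element, then (M3) shows that $X$ is already $q$-adic at $A$. Assume that $A$ has none.

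Form $Z$. Under $P_0$, it satisfies (M3). It is also $q$-adic at all earlier sets, because that family is closed under taking subsets and $|\mathcal P|$ is a power of $q$. Put
$$\delta=q^{-\lceil K\lambda(h(A)+2\varepsilon)\rceil}.$$
Every value of $Z_A$ has probability at least $|\mathcal P|^{-t}q^{-K\lambda(h(A)+\varepsilon)}\ge\delta$. For $v\in A$, the probabilities of values of $Z_{A-v}$ are therefore powers of $q$ that are at least $\delta$, and hence multiples of $\delta$. So $-P_0(Z_A=\cdot)$ is an $A$-cycle modulo $\delta$.

Lemma 9(b) gives an $A$-correction with $|\varphi|\le cq^{-\varepsilon K\lambda}\le\frac12$ such that, under $P=(1+\varphi)P_0$, all probabilities of $Z_A$ are multiples of $\delta$. By (C1), the marginals of earlier sets are unchanged.

Condition (M3) for $v=(T,i)$ also survives. If $A\not\subseteq V_T+v$, this follows from (C1). Otherwise $A\subseteq V_T$, because $A$ has no free element, and it follows from (C2). So $Z$ is a $3\varepsilon$-model under $P$, and for each value $z$,
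$$P(Z_A=z)=\delta\,\nu(z),\qquad \nu(z)\in\{1,\dots,q^s\},\qquad s=\lceil5\varepsilon K\lambda\rceil+1.$$

Given $Z$, choose a uniform label in $\{1,\dots,\nu(Z_A)\}\subseteq\mathbb Z/q^s\mathbb Z$. Then choose uniformly a vector $(b_v)_{v\in A}$ over $\mathbb Z/q^s\mathbb Z$ whose sum is the label. Put $X'_v=(Z_v,b_v)$ for $v\in A$, and $X'_v=Z_v$ otherwise. We check the required properties.

* Every value of $X'_A$ has probability $\delta q^{-s(|A|-1)}$, so $X'$ is $q$-adic at $A$.
* Any proper subfamily of the $b_v$ is uniform and independent of $Z$. So $X'$ is $q$-adic at the earlier sets, and (M3) persists, with the enlarged alphabets, whenever $A\not\subseteq V_T+v$.
* In the remaining case $A\subseteq V_T$, condition (M3) persists because the conditional law of $b$ given $Z$ depends only on $Z_A$.
* Each probability in (M1) is multiplied by a factor between $q^{-st}$ and 1.

Thus $X'$ is a $(3+6t)\varepsilon$-model. Since $\varepsilon$ was arbitrary, the induction is complete.

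### Stage 3: making the probabilities equal

Take an $\varepsilon$-model that is $q$-adic at every set. For $S\subseteq N$, let $q^{-a_S}$ be the probability of the observed value of $X_{V_S}$. Define
$$c_U=\sum_{S\subseteq U}(-1)^{|U\setminus S|}a_S,\qquad\text{so that}\qquad a_S=\sum_{U\subseteq S}c_U.$$
Each $c_U$ is an integer-valued function of $X_{V_U}$, and it varies by at most $2^{n+1}\varepsilon\lambda$. Let $c_U^*$ be its maximum.

Given $X$, choose independent uniform labels $B_U\in\{1,\dots,q^{c_U^*-c_U}\}$, and put
$$\omega_S=\big(X_{V_S},(B_U)_{U\subseteq S}\big).$$
Every value of $\omega_S$ has probability $q^{-m(S)}$, where $m(S)=\sum_{U\subseteq S}c_U^*$. Moreover,
$$|m(S)-\lambda h(S)|\le(1+2^{2n+1})\varepsilon\lambda.$$
The variable $X_{(T,i)}$ is a function of $\omega_{\{i\}}$. It is independent of $\omega_T$, because the conditional law of the labels in $\omega_T$ given $X$ depends only on $X_{V_T}$. Rescaling $\varepsilon$ finishes the proof. ∎

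## 5. Proof of Theorem 1

The interior point $f$ is strict, so Section 2 applies. We construct the data required by Proposition 8.

**Rates.** For $0<\theta\le1$, put $\gamma=\theta/(2n)$ and
$$h(S)=f(S)-\theta\chi(S)-\gamma|S|.$$
Fix $\theta$ so small that $h\in\overline\Gamma_n$, $|h-f|\le\frac14$ everywhere, and $\theta|\Pi|\le\frac12$.

Let $w=(T,S,J)$ be a step. For $i\in S\setminus T$, let $\nu_i$ be the number of slots in $\Pi_w$ whose pivot lies in $E_i$, and put
$$p_i=|J\cap E_i|-\theta\nu_i\ge0.$$
For $T\subsetneq U\subsetneq S$, (2) gives
$$\sum_{i\in U\setminus T}p_i\le f(U)-f(T)-1\le h(U)-h(T)-\tfrac12.$$
For $U=S$, (3) gives
$$\sum_{i\in S\setminus T}p_i=f(S)-f(T)-\theta|\Pi_w|\le h(S)-h(T)-\tfrac\theta2.$$
So $(p_i+\gamma)_i$ lies in the independence polytope of the polymatroid $U\mapsto h(T\cup U)-h(T)$ on $S\setminus T$.

By Edmonds' theorem [Ed], every point of this polytope is dominated by a convex combination of greedy vectors. The greedy vector of an ordering $i_1,i_2,\dots$ of $S\setminus T$ has $i_k$-coordinate $h(T_k)-h(T_{k-1})$, where $T_k=T\cup\{i_1,\dots,i_k\}$. Fix such a combination dominating $(p_i+\gamma)_i$ for every step.

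**Parameters.** Apply Proposition 10 to $h$ with $\varepsilon=\gamma/8$. Choose a positive integer $b$ so large that
$$\big|(1+1/b)^{|\mathcal W|}\,m(S)/\lambda-h(S)\big|\le\gamma/4\quad\text{for all }S.\tag{10}$$
All these choices are now fixed, and we let $L\to\infty$. Put
$$B=b^{|\mathcal W|},\qquad L_0=\lceil L/B\rceil,\qquad d_0=\lfloor\theta L_0\rfloor,\qquad d=Bd_0.$$
We use an auxiliary alphabet $\Sigma_0$ and the final alphabet $\Sigma$:
$$\Sigma_0=(\mathbb Z_q^{d_0})^\Pi\oplus\mathbb Z_q^{L_0-d_0|\Pi|},\qquad D=\mathbb Z_q^d,\qquad\Sigma=D^\Pi\oplus\mathbb Z_q^{L-d|\Pi|}.$$
Let $\Xi_w^0$ and $\Lambda_w^0$ be the objects of Section 2 for $\Sigma_0$.

**Maps for one step.** A *block* consists of $\lfloor L_0/\lambda\rfloor$ independent copies of the source. Its *$S$-part* is the tuple of its copies of $\omega_S$.

Fix $w=(T,S,J)$. Assign orderings of $S\setminus T$ to the copies in a block, in the proportions fixed above, up to rounding. From a copy with ordering $i_1,i_2,\dots$, extract the variables $X_{(T_{k-1},i_k)}$.

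The $k$th of these is uniform and independent of $\omega_{T_{k-1}}$, which determines $\omega_T$ and all the earlier ones. So the symbols extracted from a block are jointly uniform and independent of its $T$-part.

The $\{i\}$-part supplies at least $L_0(p_i+\gamma-\varepsilon)-O(1)$ symbols of $\mathbb Z_q$. The group $\Sigma_0^{J\cap E_i}$ has
$$L_0|J\cap E_i|-d_0\nu_i=L_0p_i+O(1)$$
coordinates that are not read by $\Lambda_w^0$. For large $L$, we can fill these with distinct extracted symbols and set the other coordinates to zero.

This defines $\Sigma_0$-valued functions $G_e^w$ of the $\{i\}$-part, for $e\in J\cap E_i$. Conditionally on the $T$-part, $G_J^w$ is uniform on $\ker\Lambda_w^0$. By (4), it is therefore conditionally uniform modulo $\Xi_w^0$. Put $G_e^w=0$ for $e\notin J$.

**Maps for all steps at once.** Take independent blocks $\beta^x$ indexed by $x\in\{0,\dots,b\}^{\mathcal W}$. Let $\mathbf 1_w$ be the unit vector in direction $w$. Define
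$$H_e^x=\sum_{w\in\mathcal W}G_e^w(\beta^{x+\mathbf 1_w}),\qquad x\in\{0,\dots,b-1\}^{\mathcal W}.$$

Fix $w=(T,S,J)$ and condition on the $T$-parts of all blocks. The blocks remain independent. List the indices $x$ in order of nondecreasing $x_w$.

The block $\beta^{x+\mathbf 1_w}$ enters $H_J^x$ only through $G_J^w$. It enters no earlier $H_J^{x'}$, since $x'+\mathbf 1_{w'}=x+\mathbf 1_w$ with $x'\neq x$ forces $x'_w=x_w+1$. Hence the classes $H_J^x+\Xi_w^0$ are conditionally independent and uniform.

Deleting $BL_0-L$ coordinates outside the slots gives a surjective homomorphism $\Sigma_0^B\to\Sigma$. Applied to each $e\in J$, it carries $(\Xi_w^0)^B$ onto $\Xi_w$. Let $H_e$ be the image of $(H_e^x)_x$. For every step, we have shown that
$$H_J+\Xi_w\text{ is uniform on }\Sigma^J/\Xi_w\text{ and independent of the }T\text{-parts}.\tag{11}$$

**Adjusting the sizes.** The tuple of the $S$-parts of all blocks is uniform on a set $\Omega'_S$ of size $q^{m'(S)}$, where
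$$m'(S)=(b+1)^{|\mathcal W|}\lfloor L_0/\lambda\rfloor\,m(S).$$
Consider the integers $g(S)=Lf(S)-d\chi(S)-m'(S)$. We have $g(\emptyset)=0$, and (10) gives
$$\big|g(S)/L-\gamma|S|\big|\le\gamma/4+o(1).$$
So $g$ is nonnegative and increasing for large $L$.

Put $\Omega_S=\Omega'_S\times\mathbb Z_q^{g(S)}$, where restriction to $T$ keeps the first $g(T)$ coordinates of the second factor. This is a system with $|\Omega_S|=q^{Lf(S)-d\chi(S)}$.

By (11), the map $\Omega_S\to\Omega_T\times\Sigma^J/\Xi_w$ sends the uniform law to the uniform law. By (3) and (4), all its fibres therefore have size
$$\frac{q^{L|J|-d(|\Pi_w|-1)}}{q^{L|J|-d|\Pi_w|}}=q^d=|D|.$$
Let $\kappa_w$ map each fibre bijectively onto $D$. Then (5) is a bijection. Proposition 8 now gives a code representing $M_f$ over $\Sigma$, and $|\Sigma|=q^L$. ∎

## 6. Proofs of the corollaries

**Corollary 2.** The ranks in an entropic matroid are joint entropies up to a common factor, which gives one direction. Conversely, an inequality that fails at an entropy vector also fails at a nearby rational interior point of $\overline\Gamma_n$. Scale that point to an integer point and apply Theorem 1. ∎

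**Corollary 3.** Define $f$ on $\{1,2,3,4\}$ as follows.

| $S$ | $1,\ 2$ | $3,\ 4$ | $34$ | other pairs | triples | $1234$ |
|---|---|---|---|---|---|---|
| $f(S)$ | 21 | 23 | 45 | 36 | 47 | 48 |

The left side of (1) is 180 and the right side is 181. The matroid $M_f$ has 88 elements and rank 48. It remains to show that $f$ is an interior point of $\overline\Gamma_4$.

Use the standard distribution in which $X_3,X_4$ are independent fair bits, $X_1=\min(X_3,X_4)$ and $X_2=\max(X_3,X_4)$. Its entropy vector $h$, in bits, has
$$h(1)=h(2)=2-\tfrac34\log_23,\qquad h(3)=h(4)=1.$$
It equals $\frac32$ on all pairs other than $34$, and 2 on the remaining nonempty sets. Put $\beta=\frac{39}2h(1)-\frac{63}4=0.0699\ldots$. Direct substitution gives
$$\begin{aligned}f=\tfrac{39}2h&+u_1+u_2+u_3+u_4+u_{12}+u_{123}+u_{124}\\&+\tfrac14(u_{13}+u_{14}+u_{23}+u_{24}+u_{34})+\beta(u_{134}+u_{234})+(\tfrac34-2\beta)u_{1234}.\end{aligned}$$
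All fifteen basis vectors $u_U$ have positive coefficients, so $f$ is an interior point. ∎

**Corollary 4.** Put
$$h^\perp(S)=h(N\setminus S)-h(N)+\sum_{i\in S}h(\{i\}).$$
Kaced [Ka] proved that some $h\in\overline\Gamma_5$ has $h^\perp\notin\overline\Gamma_5$ (see also [Cs, §4]). The cone is closed and $h\mapsto h^\perp$ is linear. So, after perturbing and scaling, some integer interior point $f$ has $f^\perp\notin\overline\Gamma_5$.

By Theorem 1, $M_f$ is entropic. Its dual satisfies
$$r^*(E_S)=|E_S|+r(E\setminus E_S)-r(E)=f^\perp(S),$$
so $r^*$ is not almost entropic. ∎

**Corollary 5.** Let $M$ be a connected matroid with at least two elements. Its *port* at an element $s$ is the access structure whose qualified sets are the subsets of $E-s$ that span $s$. A polymatroid $g$ with $g(s)=1$ *realizes* the port if $g(X+s)-g(X)$ is 0 for qualified $X$ and 1 otherwise. We use the following facts from [BD, BK]; see also [Cs, §§2–3].

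* If $M$ is entropic, its port is ideal.
* The port of $M^*$ is the dual of the port of $M$.
* Every polymatroid $g$ realizing the port of $M$ has $g(e)\ge1$ for all $e$. If equality holds for all $e$, then $g$ is the rank function of $M$.

Suppose the port of $M$ has perfect schemes whose ratios tend to 1. By compactness and the last fact, their normalized entropy vectors converge to the rank function of $M$. So $M$ is almost entropic. If the schemes are multilinear, then $M$ also satisfies (1).

Being almost entropic and satisfying (1) are both preserved by direct sums, and restrictions of entropic matroids are entropic. Passing to suitable components in Corollaries 4 and 3, we obtain a connected entropic matroid whose dual is not almost entropic, and a connected entropic matroid violating (1). Their ports have the two stated properties. ∎

**Remark.** The alphabets produced by the proof are very large, and their sizes are perfect powers. We do not determine the smallest alphabet admitting a non-multilinear matroid, or whether an alphabet of prime size admits one.
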